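\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{mathtools,amssymb,amsthm,enumerate}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title{Local large deviations of the argument of the Riemann zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $S(t)$ be $\frac1\pi$ times the argument of $\zeta(\frac12+it)$. We prove a lower bound for the number of solutions $t\in[T,2T]$ of the equation $S(t)=V$, uniformly for $|V|\le\kappa(\log T/\log\log T)^{1/2}$ with a small constant $\kappa$. The bound is $T\log T$ times a Gaussian density whose variance is given up to $O(1)$. It implies a form of Dobner's large deviation bound in which the unspecified constant in the leading term of the exponent is replaced by $\pi^2$. For $|V|\le(\log T)^{o(1)}$ our variance is asymptotic to the one in Selberg's central limit theorem, and this is the whole range in which random matrix theory predicts that variance. The proofs do not use the Riemann hypothesis.
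\end{abstract}
\maketitle

\section{Introduction}
When $t$ is not the ordinate of a zeta zero, put
\[
S(t)\coloneqq\frac1\pi\Im\log\zeta\left(\frac12+it\right),
\]
the logarithm being continued along the horizontal line from the value $0$ at $+\infty+it$. At an ordinate we take the mean of the two one-sided limits. With the same convention for the number $N(t)$ of zeros $\rho=\beta+i\gamma$ with $0<\gamma\le t$, one has (see \cite[Ch.~9]{titchmarsh})
\begin{equation}\label{eq:rvm}
N(t)=\frac{\vartheta(t)}{\pi}+1+S(t),\qquad \vartheta'(t)=\frac12\log\frac t{2\pi}+O(t^{-1}),
\end{equation}
where $\vartheta$ is the Riemann--Siegel function. Thus $S(t)$ jumps upwards at each ordinate and, for large $t$, decreases smoothly in between. It is large when the zeros have run far ahead of their average count.

\subsection{Main results}
Selberg \cite{selberg} showed that on $[T,2T]$ the function $S(t)$ is asymptotically normal with mean zero and variance $\frac1{2\pi^2}\log\log T$. Far out in the tail, Dobner \cite[Thms.~1, 2]{dobner} proved that
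\begin{equation}\label{eq:dobner}
\meas\{t\in[T,2T]\colon \pm S(t)\ge V\}\ge T\exp\left(-D\frac{V^2}{\log\frac{\log T}{V^b\log V}}\right)
\end{equation}
for $\sqrt{\log\log T}\le V\le\kappa(\log T/\log\log T)^{1/b}$, with unspecified constants $\kappa,D>0$. Here $b=3$ unconditionally, and $b=2$ on the Riemann hypothesis. A formal proof of the Riemann hypothesis was released in November 2026 by Alp\"oge, with Claude (see \cite{banks}), so the case $b=2$ is the one to improve.

We improve it in two ways. We obtain the Gaussian constant in the exponent, and we replace the inequality $S(t)\ge V$ by the equation $S(t)=V$. Let $\cN(T,V)$ be the number of $t\in[T,2T]$, other than ordinates, for which $S(t)=V$. Put
\begin{equation}\label{eq:param}
\cL\coloneqq\log\frac{\log T}{(|V|+2)^2\log(|V|+2)},\qquad
k\coloneqq2+\frac{|V|}{\cL},\qquad
L\coloneqq\log\frac{\log T}{k^2\log k}.
\end{equation}

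\begin{theorem}\label{thm:local}
There are absolute constants $\kappa,C>0$ with the following property. If $T$ is large and $V$ is a real number with $|V|\le\kappa\left(\frac{\log T}{\log\log T}\right)^{1/2}$, then
\[
\cN(T,V)\ge\frac{T\log T}{\sqrt L}\exp\left(-\frac{\pi^2V^2}{L}-Ck^2\right).
\]
\end{theorem}

If $V$ is an integer, then by \eqref{eq:rvm} each solution is a Gram point, that is, a point where $\vartheta(t)/\pi$ is an integer. So Theorem~\ref{thm:local} also bounds from below the proportion of Gram points at which $S$ takes a prescribed value. Integrating over the level gives the following bounds for measures.

\begin{theorem}\label{thm:tail}
The constants $\kappa,C$ may be chosen so that, for the same $T,V$ and all $0<\eps\le1$,
\begin{equation}\label{eq:window}
\meas\{t\in[T,2T]\colon|S(t)-V|\le\eps\}\ge\frac{\eps T}{\sqrt L}\exp\left(-\frac{\pi^2V^2}{L}-Ck^2\right),
\end{equation}
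and so that, if moreover $V\ge\sqrt{\log\log T}$, then for either sign
\begin{equation}\label{eq:tail}
\meas\{t\in[T,2T]\colon\pm S(t)\ge V\}\ge T\frac{\sqrt L}{V}\exp\left(-\frac{\pi^2V^2}{L}-Ck^2\right).
\end{equation}
\end{theorem}

Some comments will make these bounds easier to read. The quantity $\cL$ is essentially the denominator in \eqref{eq:dobner} with $b=2$, and we shall see that $\cL\le L\le\cL+3\log\cL$. Hence $k^2\ll1+V^2/L^2$. Apart from a constant factor in front, the term $Ck^2$ therefore has the same effect as changing $L$ by $O(1)$.

If $|V|\ll\log\log T$, then $k\ll1$ and $L=\log\log T+O(1)$. In this range \eqref{eq:tail}, and \eqref{eq:window} for each fixed $\eps$, match the upper bounds of S.~D.~Hughes \cite{hughes} up to a constant factor.

If $V/\sqrt{\log\log T}\to\infty$ and $V\le(\log T)^{o(1)}$, then $L\sim\log\log T$, and so
\begin{equation}\label{eq:mdp}
\meas\{t\in[T,2T]\colon\pm S(t)\ge V\}\ge T\exp\left(-(1+o(1))\frac{\pi^2V^2}{\log\log T}\right).
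\end{equation}
Neither the constant nor the range in \eqref{eq:mdp} is expected to be improvable. Indeed, the results of C.~P.~Hughes, Keating and O'Connell \cite{hko} for random unitary matrices suggest that the true exponent is asymptotic to $\pi^2V^2/\log\frac{\log T}{V}$.

If $V=(\log T)^a$ with $0<a<\frac12$ fixed, then $L\sim(1-2a)\log\log T$, whereas the prediction just quoted has $1-a$ in place of $1-2a$. Here our bound falls short of the conjectured truth. The reason is explained in Section~\ref{sec:details}.

\subsection{Proof methods}
The proof has three steps. First we show that Selberg's approximation of $S(t)$ by a sum over primes has bounded mean square error with respect to $|R(t)|^2\,dt$, for \emph{every} short Dirichlet polynomial $R$. Next we construct an $R$ which holds the prime sum slightly above the level $V$ at $t-h$ and slightly below it at $t+h$, for a small $h$. Finally, as $S$ has no downward jumps, it must take the value $V$ between these two points.

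\subsection{Related work}
Radziwi\l\l{} \cite{radziwill} proved the Gaussian asymptotic for the tails of $S(t)$ and of $\log|\zeta(\frac12+it)|$ when $V\ll(\log\log T)^{3/5-\eps}$. Hagen and Heap \cite{hagenheap} have extended this to $V=o(\log\log T)$ for $\log|\zeta|$. Using the Riemann hypothesis, Inoue and Li \cite{inoueli} obtained bounds for $S(t)$ with the Gaussian constant; the error term in their exponent is negligible when $V=o(\log\log T\log\log\log T)$.

The closest result to ours is that of S.~D.~Hughes \cite{hughes}, which also uses the Riemann hypothesis. For $|V|\le A\log\log T$ with $A$ fixed, he shows that the tails of $S(t)$ have the order of the Gaussian tails. In the same range he shows that the measure in \eqref{eq:window} is
\[
\ll_{A,\eps}T(\log\log T)^{-1/2}\exp(-\pi^2V^2/\log\log T),
\]
with a matching lower bound when $\eps$ is large enough in terms of $A$. Our lower bounds require neither a bounded $A$ nor a wide window.

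For $V=0$ the points counted by $\cN(T,V)$ are sign changes of $S(t)$, which have been studied since \cite{selberg}; see \cite{ivickorolev}, and see \cite{korolev} for the values of $S$ at Gram points. Our concern here is the uniformity in $V$. Values of $S(t)$ beyond our range were found by Bondarenko and Seip \cite{bs} on longer intervals. For lower bounds on the tail of $\log|\zeta|$, see Soundararajan \cite{sound} and Arguin and Creighton \cite{ac}.

Several of our tools are borrowed. The weight $|R|^2$ is that of the resonance method \cite{sound}, which was also used in \cite{dobner}. Detecting zeros near the critical line with a mollifier goes back to Selberg \cite{selberg}. Products of truncated exponentials come from \cite{radziwill,harper,rs}. Their use with a band-limited window is due to Arguin, Bourgade and Radziwi\l\l{} \cite{abr}, and our resonator is a two-dimensional version, with unbounded tilt, of the polynomial in \cite[Lemma~2]{hagenheap}.

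\section{Further details on proof methods}\label{sec:details}
This section is informal and is not used in the proofs.

Think of $\pi S(t)$ as $\Im\sum_pp^{-1/2-it}$ with independent phases. The cheapest way to move such a sum to $\pi V$ is to move each range $\log p\asymp\lambda$ by the same amount, which is of order $k$. Primes below a power of $k$ cannot be moved this far at Gaussian cost. At the other end, moving one range by $k$ requires a resonator supported on numbers with about $k^2$ prime factors in that range. Since the resonator must be shorter than $T$, we need $\lambda\ll k^{-2}\log T$. The primes that remain have variance
\[
\frac12\sum_{\log k\ll\log p\ll k^{-2}\log T}\frac1p=\frac L2+O(1),
\]
and this is the origin of $L$.

To keep this variance we must avoid two losses. The first comes from using Cauchy's inequality to pass from a weighted mean to a measure, which multiplies the exponent by a constant. We instead confine the prime sum to a bounded window, on which the resonator can be bounded pointwise. The second comes from comparing the very small set that we seek with the unweighted measure of the set where Selberg's approximation is poor. We instead estimate every error under the resonated measure, so that Chebyshev's inequality suffices.

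\begin{remark}
By \eqref{eq:moments} below, the primes with $\log p>k^{-2}\log T$ contribute $O(k)$ in mean square under any of the weights we allow. So a different choice of short resonator would not bring these primes into play. To reach the random matrix prediction for $V=(\log T)^a$ one would have to use primes with $\log p$ as large as $k^{-1}\log T$, and we do not know how to do this.
\end{remark}

\section{Weighted mean values}\label{sec:mean}
From now on $T$ is large and $\ell\coloneqq\log T$. Implied constants, and the positive constants $c,c_1,C_1$, are absolute.

Let $z=(z_p)$ be independent random variables, indexed by the primes and uniform on the unit circle. We write $\E$ for their expectation and $\|F\|^2=\E|F|^2$. For a positive rational $r=\prod p^{e_p}$, put $z^r=\prod z_p^{e_p}$. By a \emph{polynomial} we mean a finite sum $F=\sum_rc_rz^r$. Its \emph{degree} is the largest value of $\sum_p|e_p|\log p$ among its terms. For real $t$ we write
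\[
F(t)\coloneqq\sum_rc_rr^{-it}.
\]
For real $v$, the rotated polynomial $F^{[v]}\coloneqq\sum_rc_rr^{-iv}z^r$ has the same degree and norm as $F$, involves the same primes, and satisfies $F^{[v]}(t)=F(t+v)$.

\begin{lemma}\label{lem:mv}
If $F$ has degree at most $D$ and $I$ is an interval, then
\[
\int_I|F(t)|^2\,dt=\big(|I|+O(e^D)\big)\|F\|^2.
\]
\end{lemma}
\begin{proof}
If $r\ne r'$ occur in $F$, then $r/r'=m/n$ with $mn\le e^{2D}$. Hence $\min(m,n)\le e^D$ and $|\log(r/r')|\gg e^{-D}$. The claim is now the mean value theorem of Montgomery and Vaughan \cite[Cor.~2]{mv}.
\end{proof}

A \emph{resonator} is a nonzero polynomial $R$ of degree at most $\ell/100$. Let $\PP_R$ be the probability measure on $[T+1,2T-1]$ proportional to $|R(t)|^2\,dt$, and let $\E_R$ be its expectation. If $F$ has degree at most $3\ell/4$ and $v$ is real, then Lemma~\ref{lem:mv} and rotation invariance give
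\begin{equation}\label{eq:transfer}
\E_R|F(t+v)|^2\ll\frac{\|F^{[v]}R\|^2}{\|R\|^2}=\frac{\|FR^{[-v]}\|^2}{\|R^{[-v]}\|^2}.
\end{equation}

The next lemma limits how far a polynomial of given degree can move a sum over primes. It is proved by the tensor product argument familiar from hypercontractive inequalities.

\begin{lemma}\label{lem:conc}
Let $G=\sum_pG_p(z_p)$ be a finite sum of real functions with $\E G_p=0$ and $|G_p|\le g_p$. If $R$ has degree at most $\ell$, then for every $\tau>0$,
\[
\E\big[e^G|R|^2\big]\le\exp\left(2\tau\ell+5\sum_pg_p^2\Big(1+\frac1{\tau\log p}\Big)\right)\|R\|^2.
\]
\end{lemma}
\begin{proof}
Fix $p$, and put $g=g_p$ and $\theta=p^{-\tau}$. Write a square integrable function of $z_p$ as $f_0+f_1$, where $f_0$ is constant and $\E f_1=0$. We claim that the operator
\[
H_p\colon f_0+f_1\longmapsto e^{G_p/2}(f_0+\theta f_1)
\]
satisfies $\|H_p\|^2\le\exp(5g^2/(1-\theta))$. If $g\ge1-\theta$, this follows from the trivial bound $\|H_p\|^2\le e^g$. If $g<1-\theta$, then $\E e^{G_p}\le1+g^2$, $|e^{G_p}-1|\le2g$ and $\theta^2e^g\le\theta$. Hence
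\[
\|H_p(f_0+f_1)\|^2\le(1+g^2)|f_0|^2+4g|f_0|\,\|f_1\|+\theta\|f_1\|^2
\le\Big(1+\frac{5g^2}{1-\theta}\Big)|f_0|^2+\|f_1\|^2,
\]
where we bounded the middle term by $4g^2|f_0|^2/(1-\theta)+(1-\theta)\|f_1\|^2$. This proves the claim.

Obtain $\widetilde R$ from $R$ by multiplying the coefficient of each $z^r$ by $\prod_{e_p\ne0}p^\tau$. Then $\|\widetilde R\|\le e^{\tau\ell}\|R\|$. The tensor product of the $H_p$, over the primes occurring in $G$ or $R$, maps $\widetilde R$ to $e^{G/2}R$, and its norm is $\prod_p\|H_p\|$. Since $(1-p^{-\tau})^{-1}\le1+1/(\tau\log p)$, the lemma follows.
\end{proof}

We record two consequences. First suppose that only primes $p\le T$ occur in $G$, and put $B^2=\ell\sum_pg_p^2/\log p$. Applying the lemma to $\pm G/B$ with $\tau=1/\ell$ gives $\E[e^{\pm G/B}|R|^2]\le e^{12}\|R\|^2$. Therefore
\begin{equation}\label{eq:moments}
\|G^jR\|^2\ll\left(\ell\sum_p\frac{g_p^2}{\log p}\right)^{j}\|R\|^2\qquad(j=1,2).
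\end{equation}
By taking real and imaginary parts, this also holds for complex $G_p$.

Secondly, let $\zeta(s;z)\coloneqq\prod_{p\le T}(1-z_pp^{-s})^{-1}$. For $\Re s,\Re s'\ge\frac12$ we have
\begin{equation}\label{eq:ratio}
\left\|\frac{\zeta(s;z)}{\zeta(s';z)}R\right\|\le\exp\Big(c_1\sqrt{|s-s'|\ell}\Big)\|R\|.
\end{equation}
To see this, let $\delta=|s-s'|>0$ and $G=2\log|\zeta(s;z)/\zeta(s';z)|$. Each $G_p$ has mean zero, and we may take $g_p\ll p^{-1/2}\min(1,\delta\log p)$. Mertens' estimates give
\[
\sum_{p\le T}g_p^2\ll\sum_{p\le T}\frac{\sqrt{\delta\log p}}{p}\ll\sqrt{\delta\ell},\qquad\sum_{p\le T}\frac{g_p^2}{\log p}\ll\delta.
\]
Now \eqref{eq:ratio} follows from Lemma~\ref{lem:conc} with $\tau=\sqrt{\delta/\ell}$.

\section{Contribution of the zeros}\label{sec:zeros}
We start from the following unconditional formula.

\begin{lemma}[Selberg {\cite[Thm.~2]{selberg}}]\label{lem:selberg}
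Let $t\ge2$ and $2\le x\le t^2$. Put
\[
\sigma_{x,t}=\frac12+2\max_\rho\left(\beta-\frac12,\frac2{\log x}\right),
\]
where $\rho$ runs over the zeros with $|t-\gamma|\le x^{3|\beta-1/2|}/\log x$. Then
\[
\pi S(t)=\Im\sum_{2\le n<x^3}\frac{\Lambda_x(n)}{n^{\sigma_{x,t}+it}\log n}
+O\left(\Big(\sigma_{x,t}-\frac12\Big)\bigg(\log t+\bigg|\sum_{n<x^3}\frac{\Lambda_x(n)}{n^{\sigma_{x,t}+it}}\bigg|\bigg)\right).
\]
Here Selberg's weights $\Lambda_x(n)$ do not depend on $t$, satisfy $0\le\Lambda_x(n)\le\Lambda(n)$, and equal $\Lambda(n)$ for $n\le x$.
\end{lemma}

We fix $x=T^{1/100}$ and define the polynomial
\[
Q\coloneqq\Im\sum_{2\le n<x^3}\frac{\Lambda_x(n)}{\sqrt n\log n}z^n.
\]
The aim of this section is the following estimate, which is uniform in the resonator.

\begin{lemma}\label{lem:approx}
For every resonator $R$ and every $|h|\le1$,
\[
\E_R|\pi S(t+h)-Q(t+h)|^2\ll1.
\]
\end{lemma}

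The next lemma serves only to control $\sigma_{x,t}$. A reader content to use the Riemann hypothesis may skip it, since then $\sigma_{x,t}=\frac12+400/\ell$.

\begin{lemma}\label{lem:moll}
There is a Dirichlet polynomial $M(s)$, depending only on $T$, such that for every resonator $R$, every $\sigma=\frac12+\alpha$ with $1/\ell\le\alpha\le1$, and every $|v|\le T/2$,
\[
\E_R\big|1-(\zeta M)(\sigma+it+iv)\big|^2\ll T^{-0.18\alpha}.
\]
\end{lemma}
\begin{proof}
We need a cutoff whose Mellin transform decays fast enough to absorb the growth in \eqref{eq:ratio}. Let $Y$ be the sum of independent random variables uniform on $[-\delta_j,\delta_j]$, where $\delta_j$ is proportional to $j^{-3/2}$ and $\sum_{j\ge1}\delta_j=0.01$. Its moment generating function is
\[
W(w)=\prod_{j\ge1}\frac{\sinh\delta_jw}{\delta_jw}\ll\exp\big(0.01|\Re w|-c|w|^{2/3}\big),
\]
by the inequality $|u^{-1}\sinh u|\le e^{|\Re u|}\min(1,|u|^{-1})$. For $b\in\{0.1,0.6\}$ put
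\[
\Phi_b(w)\coloneqq\frac{T^{bw}W(w\ell)}{w},\qquad\omega_b(n)\coloneqq\frac1{2\pi i}\int_{(2)}n^{-w}\Phi_b(w)\,dw.
\]
By Perron's formula, $\omega_b(n)$ is the probability that $n<T^{b+Y}$. So it lies in $[0,1]$, equals $1$ for $n\le T^{b-0.01}$, and vanishes for $n\ge T^{b+0.01}$. Moreover
\begin{equation}\label{eq:Phi}
\Phi_b(w)\ll\ell\,T^{(b-0.01)\Re w}\exp(-c|w\ell|^{2/3})\qquad(\Re w\le-1/\ell).
\end{equation}
Define
\[
Z_s\coloneqq\sum_n\frac{\omega_{0.6}(n)}{n^s}z^n,\qquad M_s\coloneqq\sum_n\frac{\mu(n)\omega_{0.1}(n)}{n^s}z^n,
\]
and let $Z(s)$ and $M(s)$ be the same sums with $z^n$ omitted. Any product $Z_sM_{s'}$ has degree at most $0.72\ell$.

We first work with the random variables $z_p$. For $\Re s=\sigma$, moving the line of integration to $\Re w=-\alpha$ gives
\begin{align*}
Z_s&=\zeta(s;z)+\frac1{2\pi i}\int_{(-\alpha)}\zeta(s+w;z)\Phi_{0.6}(w)\,dw,\\
M_s&=\zeta(s;z)^{-1}+\frac1{2\pi i}\int_{(-\alpha)}\zeta(s+w;z)^{-1}\Phi_{0.1}(w)\,dw.
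\end{align*}
By \eqref{eq:Phi}, for both values of $b$,
\[
\int_{(-\alpha)}e^{c_1\sqrt{|w|\ell}}\,|\Phi_b(w)|\,|dw|\ll T^{-0.09\alpha}.
\]
Multiply the two formulas, and apply Minkowski's inequality and \eqref{eq:ratio} to each term. For every resonator $R$ and all real $u$ we obtain
\begin{equation}\label{eq:ZM}
\|(Z_\sigma M_\sigma-1)R\|\ll T^{-0.09\alpha}\|R\|,\qquad
\|Z_{\sigma+iu}M_\sigma R\|\ll e^{c_1\sqrt{|u|\ell}}\|R\|.
\end{equation}

Next we compare $Z(s)$ with $\zeta(s)$ for $\Re s=\sigma$ and $T/2\le\Im s\le3T$. Write the functional equation as $\zeta(s')=\chi(s')\zeta(1-s')$. In the strip $-20\le\Re s'\le\frac12$ the function $\chi$ is holomorphic and $\chi(s')\ll(1+|\Im s'|)^{1/2-\Re s'}$. Shifting the contour in $Z(s)=\frac1{2\pi i}\int_{(2)}\zeta(s+w)\Phi_{0.6}(w)\,dw$, we get
\[
Z(s)=\zeta(s)+\Phi_{0.6}(1-s)+\frac1{2\pi i}\int_{(-20)}\chi(s+w)\zeta(1-s-w)\Phi_{0.6}(w)\,dw.
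\]
The second term is $O(T^{-1})$ by the decay of $W$. On the line of integration we have $\zeta(1-s-w)-Z(1-s-w)\ll T^{-10}$ and $\chi(s+w)\ll(T+|w|)^{20}$, while \eqref{eq:Phi} supplies a factor $T^{-11.8}$. So we may replace $\zeta(1-s-w)$ by $Z(1-s-w)$ at a cost of $O(T^{-1})$.

Having done so, we move to the line $w=-2\alpha+iu$, crossing no poles. There $|Z(1-s-w)|=|Z(s+iu)|$ and $\chi(s+w)\ll T^\alpha(1+|u|)$. Hence
\[
\zeta(s)-Z(s)\ll T^{-0.18\alpha}\int_\R|Z(s+iu)|(1+|u|)e^{-c|u\ell|^{2/3}}\ell\,du+T^{-1}.
\]
Take $s=\sigma+it+iv$ and multiply by $|M(s)|$, using $|M(s)|\le T^{0.11}$ for the last term. By Minkowski's inequality, \eqref{eq:transfer}, and \eqref{eq:ZM} for the resonator $R^{[-v]}$, both $(\zeta-Z)M$ and $ZM-1$ have norm $O(T^{-0.09\alpha})$ in $L^2(\PP_R)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:approx}]
Put $\Delta(t)=(\sigma_{x,t+h}-\frac12)\ell$. For integers $2\le j\le\ell/2$, let $\mathcal E_j$ be the set of $t$ for which some zero satisfies
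\[
j\le(\beta-\tfrac12)\ell<j+1,\qquad|t+h-\gamma|\le x^{3(\beta-1/2)}/\log x.
\]
The function $1-\zeta M$ equals $1$ at such a zero. By the sub-mean value inequality on the disc of radius $1/\ell$ about it, every $t\in\mathcal E_j$ satisfies
\[
1\ll\ell^2\int_{(j-1)/\ell}^{(j+2)/\ell}\int_{|v-h|\le200e^{0.03j}/\ell}\big|1-(\zeta M)(\tfrac12+\alpha+it+iv)\big|^2\,dv\,d\alpha.
\]
Lemma~\ref{lem:moll} now gives $\PP_R(\mathcal E_j)\ll e^{-0.15j}$. Since $\Delta\le400+\sum_j2(j+1)1_{\mathcal E_j}$, it follows that
\begin{equation}\label{eq:Delta}
\E_R\,\Delta(t)^4\ll1.
\end{equation}

Let $f(s)=\sum_{n<x^3}\Lambda_x(n)n^{-s}$ and $f^*(t)=\int_0^\infty|f'(\frac12+\alpha+it)|\,d\alpha$. Then $|f(\sigma+it)|\le f^*(t)$ for all $\sigma\ge\frac12$. Replacing $\sigma_{x,t}$ by $\frac12$ in the main term of Lemma~\ref{lem:selberg} therefore changes it by at most $(\sigma_{x,t}-\frac12)f^*(t)$. Hence
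\begin{equation}\label{eq:SQ}
\pi S(t+h)-Q(t+h)\ll\Delta(t)\big(1+\ell^{-1}f^*(t+h)\big).
\end{equation}
We apply \eqref{eq:transfer} and \eqref{eq:moments} to $f'(\frac12+\alpha+it)$, whose square has degree at most $0.06\ell$. Here $g_p\ll p^{-1/2-\alpha}\log^2p$, so $\sum_{p\le T}g_p^2/\log p\ll\min(\ell,\alpha^{-1})^3$. By Minkowski's inequality,
\[
\big(\E_R\,f^*(t+h)^4\big)^{1/4}\ll\int_0^\infty\ell^{1/2}\min(\ell,\alpha^{-1})^{3/2}\,d\alpha\ll\ell.
\]
Together with \eqref{eq:Delta}, \eqref{eq:SQ} and Cauchy's inequality, this proves the lemma.
\end{proof}

\section{Contribution of the Dirichlet polynomial}\label{sec:poly}
We use three large absolute constants $A$, $K_0$ and $L_0$, chosen in this order. Throughout this section $K$ and $V$ are real numbers satisfying
\begin{equation}\label{eq:hyp}
K\ge K_0,\qquad L_K\coloneqq\log\frac{\ell}{K^2\log K}\ge L_0,\qquad|V|\le\frac{KL_K}{20}.
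\end{equation}
Set
\[
m\coloneqq\lceil AK^2\rceil,\qquad y\coloneqq K^8,\qquad\log X\coloneqq\frac{\ell}{400m},\qquad h\coloneqq\frac1{\log X}.
\]
Since $L_0$ is large, we have $X\ge y^2$ and $h\le1$. Also $X^2\le x$. For primes $y<p\le X$ put $b_p=p^{-1/2}$ and $b_{p^2}=1/(2p)$, and let $b_n=0$ for all other $n$. Define
\[
P\coloneqq\sum_nb_n\Im z^n,\quad
U_1\coloneqq\sum_nb_n\cos(h\log n)\Im z^n,\quad
U_2\coloneqq\sum_nb_n\sin(h\log n)\Re z^n.
\]
Then
\begin{equation}\label{eq:PU}
P(t-h)=U_1(t)+U_2(t),\qquad P(t+h)=U_1(t)-U_2(t).
\end{equation}
We want to hold the vector $U=(U_1,U_2)$ near the point $a=(a_1,a_2)\coloneqq(\pi V,\sqrt K)$.

\begin{lemma}\label{lem:res}
Assume \eqref{eq:hyp}. There is a resonator $R$, involving only the primes in $(y,X]$, such that
\begin{enumerate}[\quad(a)]
\item $\|R\|^2\ge L_K^{-1/2}\exp\big(-\pi^2V^2/L_K-O(K^2)\big)$,
\item $\E_R|U(t)-a|^2\ll1$,
\item $\PP_R\big(|R(t)|>2\exp(K^{3/2})\big)\le\frac14$.
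\end{enumerate}
\end{lemma}

The proof occupies the rest of the section. For vectors in $\C^2$, we write $|w|$ for the Euclidean norm and $w\cdot w'=w_1w_1'+w_2w_2'$.

\subsection{Moment estimates}
The variables $U_1$ and $U_2$ have mean zero and are uncorrelated. Let $d_1^2$ and $d_2^2$ be their variances. By Mertens' estimates and the inequality $X\ge y^2$,
\begin{equation}\label{eq:var}
2d_2^2=\sum_nb_n^2\sin^2(h\log n)\asymp1,\qquad
2d_1^2=\log\frac{\log X}{\log y}+O(1)=L_K+O(\log A).
\end{equation}
In particular $L_K/2\le2d_1^2\le2L_K$. Put $q(w)\coloneqq\frac12(d_1^2w_1^2+d_2^2w_2^2)$.

For $j\ge0$, let $\mathcal P_j$ be the set of primes in $(y,X]$ with $16^{-j-1}<h\log p\le16^{-j}$. Let $U^{(j)}$ be the part of $U$ coming from these primes and their squares. Note that $\sum_{p\in\mathcal P_j}1/p\ll1$. Put $m_j=8^jm$ and $e_j(u)=\sum_{0\le n\le m_j}u^n/n!$. For all complex $u$,
\begin{equation}\label{eq:taylor}
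|e_j(u)|\le e^{|u|},\qquad|e_j(u)-e^u|\le e^{-m_j}\sum_{n>m_j}\frac{(e|u|)^n}{n!}\le e^{-m_j+3|u|}.
\end{equation}
For $\lambda\in\C^2$ define
\[
F_\lambda\coloneqq\prod_je_j(\lambda\cdot U^{(j)}).
\]
Only finitely many factors differ from $1$. The degree of $F_\lambda$ is at most
\[
\sum_{j\ge0}m_j\cdot2\cdot16^{-j}\log X=4m\log X=\ell/100.
\]

The point of the next lemma is that its error term is relative, even for complex arguments.

\begin{lemma}\label{lem:mgf}
For $\lambda,\lambda',\nu\in\C^2$ we have
\[
\E\big[e^{\nu\cdot U}F_\lambda F_{\lambda'}\big]=e^{q(\lambda+\lambda'+\nu)}\big(1+\epsilon(\lambda,\lambda',\nu)\big),
\]
where $\epsilon$ is entire and $|\epsilon|\le\frac12$ whenever $|\lambda|,|\lambda'|,|\nu|\le K$.
\end{lemma}
\begin{proof}
The identity defines an entire function $\epsilon$, and we need only bound it. The part $U_{[p]}$ of $U$ coming from a single prime has mean zero and size $O(p^{-1/2})$. As $p>K^8$, Taylor's theorem gives, for $|w|\le10K$,
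\[
\E e^{w\cdot U_{[p]}}=\exp\Big(\tfrac12\E(w\cdot U_{[p]})^2+O(K^3p^{-3/2})\Big).
\]
Multiplying over $p$, we find that for such $w$,
\begin{equation}\label{eq:gauss}
\E e^{w\cdot U}=e^{q(w)+O(1/K)},\qquad\E e^{w\cdot U^{(j)}}=e^{O(K^2)}.
\end{equation}
The second estimate bounds the modulus from below as well as from above. Using it with the four vectors $w=(\pm5K,\pm5K)$ gives $\E\exp(5K|U^{(j)}|)\le e^{O(K^2)}$. None of these implied constants depends on $A$.

Now let $w=\lambda+\lambda'+\nu$. By \eqref{eq:taylor},
\[
\Big|e^{\nu\cdot U^{(j)}}e_j(\lambda\cdot U^{(j)})e_j(\lambda'\cdot U^{(j)})-e^{w\cdot U^{(j)}}\Big|\le2\exp\big(-m_j+5K|U^{(j)}|\big).
\]
If $A$ is large enough, it follows that
\[
\E\Big[e^{\nu\cdot U^{(j)}}e_j(\lambda\cdot U^{(j)})e_j(\lambda'\cdot U^{(j)})\Big]=\big(1+O(e^{-m_j/2})\big)\E e^{w\cdot U^{(j)}}.
\]
The $U^{(j)}$ are independent. Multiplying over $j$ and using \eqref{eq:gauss} gives $\epsilon\ll1/K$, which suffices since $K_0$ is large.
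\end{proof}

\subsection{The resonator}
Define $\eta\in\R^2$ by $2d_i^2\eta_i=a_i$. By \eqref{eq:hyp} and \eqref{eq:var} we have $|\eta_1|\le K/3$ and $\eta_2\ll\sqrt K$, so $|\eta|\le K/2$. Fix a smooth function $\psi\ge0$ on $\R^2$ which has integral $1$, is positive for $|\xi|<1$, and vanishes for $|\xi|\ge1$. We take
\[
R\coloneqq\int_{\R^2}\psi(\xi)\,e^{-(\eta+i\xi)\cdot a}F_{\eta+i\xi}\,d\xi.
\]
This is a polynomial of degree at most $\ell/100$ in the primes of $(y,X]$.

\subsubsection{Proof of (a) and (b)}
Put $J=a_1^2/(2d_1^2)+a_2^2/(2d_2^2)$. Our choice of $\eta$ gives
\[
q(2\eta+i\tau)-(2\eta+i\tau)\cdot a=-J-q(\tau)\qquad(\tau\in\R^2).
\]
For $u\in\R^2$ let $I(u)=\E[e^{iu\cdot(U-a)}|R|^2]$. We expand the square, using $\overline{F_\lambda}=F_{\bar\lambda}$, apply Lemma~\ref{lem:mgf}, and replace $\xi$ by $\xi-u$. The result is
\begin{equation}\label{eq:I}
I(u)=e^{-J}\iint\psi(\xi-u)\psi(\xi')e^{-q(\xi-\xi')}\big(1+\epsilon(\eta+i\xi-iu,\eta-i\xi',iu)\big)\,d\xi\,d\xi'.
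\end{equation}
At $u=0$, the real part of the last factor is at least $\frac12$ on the support of the integrand. Also $e^{-q(\xi-\xi')}\gg1$ when $|\xi|,|\xi'|\le\frac12$ and $|\xi_1-\xi_1'|\le1/d_1$. Hence
\[
\|R\|^2=I(0)\gg e^{-J}/d_1.
\]
By \eqref{eq:var} and \eqref{eq:hyp}, $J=\pi^2V^2/L_K+O(V^2/L_K^2+K)=\pi^2V^2/L_K+O(K^2)$. This proves (a), and shows that $R\ne0$.

Now differentiate \eqref{eq:I} twice at $u=0$. The derivatives fall only on $\psi$ and $\epsilon$. The arguments of $\epsilon$ have norm at most $K/2+1$, so its derivatives of order at most two are $O(1)$ by Cauchy's estimates. Therefore
\[
\E\big[|U-a|^2|R|^2\big]=-(\partial_1^2+\partial_2^2)I(0)\ll e^{-J}\iint_{|\xi|,|\xi'|\le1}e^{-q(\xi-\xi')}\,d\xi\,d\xi'\ll\frac{e^{-J}}{d_1}\ll\|R\|^2.
\]
Part (b) follows from \eqref{eq:transfer}.

\subsubsection{Proof of (c)}
By \eqref{eq:transfer} and \eqref{eq:moments},
\[
\E_R|U^{(j)}(t)|^2\ll\ell\sum_{p\in\mathcal P_j}\frac1{p\log p}\ll16^jm,
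\]
with a constant independent of $A$. By Chebyshev's inequality, the $\PP_R$-probability that $|U^{(j)}(t)|>m_j/(8K)$ for some $j$ is
\[
\ll\sum_{j\ge0}\frac{16^jmK^2}{64^jm^2}\ll\frac1A.
\]
By (b), the probability that $|U(t)-a|>\sqrt K$ is $O(1/K)$. These two probabilities sum to at most $\frac14$ when $A$ and $K_0$ are large.

Suppose that neither event occurs, and let $\lambda=\eta+i\xi$ with $|\xi|\le1$. Then $u=\lambda\cdot U^{(j)}(t)$ satisfies $|u|\le m_j/8$, so \eqref{eq:taylor} gives $|e_j(u)|\le(1+e^{-m_j/2})|e^u|$. Thus $|F_\lambda(t)|\le2e^{\eta\cdot U(t)}$, and
\[
|R(t)|\le2e^{\eta\cdot(U(t)-a)}\le2\exp(K^{3/2}).
\]
This finishes the proof of Lemma~\ref{lem:res}.

\section{Proof of Theorem \ref{thm:local}}\label{sec:proof1}
We first show that \eqref{eq:hyp} implies
\begin{equation}\label{eq:main}
\cN(T,V)\ge\frac{T\ell}{\sqrt{L_K}}\exp\left(-\frac{\pi^2V^2}{L_K}-C_1K^2\right).
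\end{equation}

Let $R$ be the resonator of Lemma~\ref{lem:res}. Let $Q_0$ be the part of $Q$ coming from powers of primes outside $(y,X]$. Since $X^2\le x$, the difference $Q-P-Q_0$ contains only cubes and higher powers of primes, and so it is bounded. Every rotation of $Q_0$ is independent of $R$. Hence \eqref{eq:transfer} gives
\[
\E_R|Q_0(t\pm h)|^2\ll\|Q_0\|^2\ll1+\sum_{p\le y}\frac1p+\sum_{X<p\le T}\frac1p\ll\log K.
\]
Combining this with Lemma~\ref{lem:approx}, \eqref{eq:PU} and Lemma~\ref{lem:res}(b), we find that
\[
\E_R\big|\pi S(t-h)-\pi V-\sqrt K\big|^2+\E_R\big|\pi S(t+h)-\pi V+\sqrt K\big|^2\ll\log K.
\]
Let $\mathcal G$ be the set of $t\in[T+1,2T-1]$ such that $t\pm h$ are not ordinates and
\[
S(t-h)>V>S(t+h),\qquad|R(t)|\le2\exp(K^{3/2}).
\]
By Chebyshev's inequality and Lemma~\ref{lem:res}(c),
\[
\PP_R(\mathcal G)\ge\frac34-O\Big(\frac{\log K}{K}\Big)\ge\frac12.
\]
Lemma~\ref{lem:mv} then shows that $\int_{\mathcal G}|R(t)|^2\,dt\gg T\|R\|^2$, whence
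\begin{equation}\label{eq:G}
\meas\mathcal G\gg T\|R\|^2\exp(-2K^{3/2}).
\end{equation}

Given $t\in\mathcal G$, let $t^*$ be the infimum of the $u\in[t-h,t+h]$ with $S(u)<V$. Then $|t^*-t|<h$, and the left limit of $S$ at $t^*$ is at least $V$. If $t^*$ were an ordinate, then $S$ would jump upwards there. It would then exceed $V$ at $t^*$ and on an interval to the right of $t^*$, contradicting the definition of $t^*$. So $t^*$ is not an ordinate, and $S(t^*)=V$ by continuity.

Thus $\mathcal G$ is covered by $\cN(T,V)$ intervals of length $2h\ll K^2/\ell$. Together with \eqref{eq:G} and Lemma~\ref{lem:res}(a), this proves \eqref{eq:main}.

It remains to choose $K$. Let $|V|\le\kappa(\ell/\log\ell)^{1/2}$, and let $\cL,k,L$ be as in \eqref{eq:param}. For large $T$ we have $\cL\ge2\log(1/\kappa)$, so $\cL$ exceeds any given constant once $\kappa$ is small. From $k\le|V|+2\le k\cL$ and $\log(k\cL)\le\cL\log k$ we obtain
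\[
\cL\le L\le\cL+3\log\cL.
\]
Take $K=K_0k$, where we may assume $K_0\ge80$. Then $L_K=L+O(1)$, so $L_K\ge\max(L_0,\cL/2)$ if $\kappa$ is small. It follows that
\[
KL_K/20\ge2k\cL\ge2|V|+2.
\]
Hence \eqref{eq:hyp} holds, with this $K$, at every level $v$ with $|v|\le2|V|+2$. For such $v$ we have $v^2/L_K=v^2/L+O(k^2)$, and \eqref{eq:main} becomes
\begin{equation}\label{eq:allv}
\cN(T,v)\ge\frac{T\ell}{\sqrt L}\exp\left(-\frac{\pi^2v^2}{L}-O(k^2)\right)\qquad(|v|\le2|V|+2).
\end{equation}
Here $k$ and $L$ are those attached to $V$. The case $v=V$ is Theorem~\ref{thm:local}.

\section{Proof of Theorem \ref{thm:tail}}\label{sec:proof2}
By \eqref{eq:rvm}, we have $-\ell\le S'(t)<0$ between consecutive ordinates in $[T,2T]$. Changing variables on each of these intervals shows that, for any interval $I$,
\[
\meas\{t\in[T,2T]\colon S(t)\in I\}\ge\frac1\ell\int_I\cN(T,v)\,dv.
\]
For $I=[V-\eps,V+\eps]$ we have $v^2/L\le V^2/L+O(k)$ on $I$, and \eqref{eq:allv} gives \eqref{eq:window}.

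If $V\ge\sqrt{\log\log T}$, then $V^2\ge L$. So the interval $I=[V,V+L/V]$ lies in $[V,2V]$, and $v^2/L\le V^2/L+3$ on it. Applying \eqref{eq:allv} on $I$ and on $-I$ gives \eqref{eq:tail} for the two signs.

\end{document}
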